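\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\clspan}{\overline{\operatorname{span}}\,}
\newcommand{\reg}{\mathrm{reg}}

\title{An intrinsic characterization of unital graph $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which unital $C^*$-algebras are graph $C^*$-algebras, and which are Cuntz-Krieger algebras, in terms of their ideals, subquotients and $K$-theory. Neither real rank zero nor pure infiniteness is assumed. As a consequence, we prove the conjecture of Eilers, Gabe, Katsura, Ruiz and Tomforde on extensions of unital graph $C^*$-algebras.
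\end{abstract}

\maketitle

\section{Introduction}

Cuntz-Krieger algebras and graph $C^*$-algebras are defined by generators and relations, and it is hard to recognize one that is presented in some other way. The classification of unital graph $C^*$-algebras in \cite{ERRS} does not settle this, since it compares two algebras that are both known to come from graphs. S.~E.~Arklint and E.~Ruiz proved in 2012 that a unital $C^*$-algebra is a Cuntz-Krieger algebra as soon as it is stably isomorphic to one \cite[Theorem~4.8]{AR}. With J.~Gabe they extended this to unital graph $C^*$-algebras in \cite{AGR}.

Criteria that do not refer to a given graph are known in two main situations. R.~Bentmann characterized the purely infinite Cuntz-Krieger algebras in \cite{Ben}, answering the question surveyed in \cite{Ark}. S.~Eilers, J.~Gabe, T.~Katsura, E.~Ruiz and M.~Tomforde characterized the graph $C^*$-algebras with exactly one nontrivial ideal in \cite{EGKRT}. They also conjectured, in \cite[Section~1]{EGKRT}, that if $C^*(E_1)$ and $C^*(E_3)$ are unital and have finitely many ideals, then a unital extension of $C^*(E_3)$ by $C^*(E_1)\otimes\K$ is a graph $C^*$-algebra exactly when its exponential map vanishes.

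In Theorem~\ref{t:main} we characterize all unital graph $C^*$-algebras. A unital $C^*$-algebra is a graph $C^*$-algebra if and only if three conditions hold. First, its primitive ideal space is obtained from a finite $T_0$-space by replacing some points with circles, and the corresponding subquotients are stably isomorphic to $\C$, to $C(\T)$, or to UCT Kirchberg algebras with suitable $K$-groups. Second, the exponential maps out of these subquotients vanish. Third, the index maps from any one circle to the type~I subquotients immediately below it are nonzero and of one sign. See Definitions~\ref{d:strat} and~\ref{d:conditions}.

The theorem gives a characterization of all Cuntz-Krieger algebras, including those with uncountably many ideals (Corollary~\ref{c:ck}). This replaces the stable isomorphism assumed in \cite[Theorem~4.8]{AR} by conditions on the algebra itself, and its purely infinite case is Bentmann's theorem. Corollary~\ref{c:rr0} treats algebras with finitely many ideals, where finite and infinite subquotients may be mixed arbitrarily. Corollary~\ref{c:ext} solves the extension problem for unital graph $C^*$-algebras and proves the conjecture of \cite{EGKRT}.

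The new part is the sufficiency of the conditions. Their necessity is close to the known structure theory in \cite{HS04,ERRS}, and the last step, from stable isomorphism to isomorphism, is quoted from \cite{AGR}. We build the graph one component at a time and choose the connecting edges so as to realize a class in $KK^1$. This scheme, and the way the class is made positive for a purely infinite component, are due to Bentmann, who builds on J.~Cuntz \cite{Cun}. His proof ends with Kirchberg's classification of non-simple purely infinite algebras, which is not available here. We instead attach each component along the ideal that it reaches, where the extension turns out to be absorbing, and apply the theorem of G.~A.~Elliott and D.~Kucerovsky \cite{EK}. The same theorem lets us lift projections without real rank zero. Absorption has been used to classify extensions in \cite{ERR,Gabe}, and it has been verified for certain extensions arising from finite graphs in \cite{FS,Chan}.

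\section{Definitions and preliminaries}

Ideals are closed and two-sided. We write $\sim$ and $\precsim$ for Murray-von Neumann equivalence and subequivalence, and $\mathcal M(B)$ and $\mathcal Q(B)$ for the multiplier and corona algebras of $B$. We use freely that a full hereditary subalgebra of a separable $C^*$-algebra is stably isomorphic to it \cite{Br}. Its inclusion is a $KK$-equivalence, and identifies the ideal lattices and the equivalence classes of projections in the stabilizations. For $KK$-theory we refer to \cite{Bl}. The exponential and index maps of an extension are $\partial_0$ and $\partial_1$. Signs are chosen so that the $KK^1$-class of an extension induces $\partial_1$, and so that $\partial_1[u]=-[1-ss^*]$ when the unitary $u$ lifts to an isometry $s$.

\begin{definition}
Graphs $E=(E^0,E^1,r,s)$ are countable and directed, and may be empty. The set $E^0_\reg$ of \emph{regular} vertices consists of those $v$ with $0<|s^{-1}(v)|<\infty$. The \emph{Toeplitz algebra} $\mathcal T(E)$ is universal for mutually orthogonal projections $p_v$, $v\in E^0$, and partial isometries $s_e$, $e\in E^1$, with $s_e^*s_f=\delta_{e,f}p_{r(e)}$ and $s_es_e^*\le p_{s(e)}$. Let $\mathcal K_E$ be its ideal generated by the projections
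\[
g_v=p_v-\sum_{e\in s^{-1}(v)}s_es_e^*,\qquad v\in E^0_\reg .
\]
The \emph{graph $C^*$-algebra} is $C^*(E)=\mathcal T(E)/\mathcal K_E$. It is unital exactly when $E^0$ is finite. It is a \emph{Cuntz-Krieger algebra} when $E$ is finite and has neither sinks nor sources.
\end{definition}

Suppose $E^0$ is finite. For $V\subseteq E^0$, let $E_V$ be the subgraph induced on $V$ and put $p_V=\sum_{v\in V}p_v$. A set $H\subseteq E^0$ is \emph{hereditary} if no edge leaves it. In that case $p_HC^*(E)p_H=C^*(E_H)$, and the ideal generated by $p_H$ is
\[
I_H=\clspan\{s_\mu s_\nu^*\mid \mu,\nu\text{ paths with }r(\mu)=r(\nu)\in H\}.
\]
The set $H$ is \emph{saturated} if every regular vertex outside $H$ emits an edge to $E^0\setminus H$. A \emph{breaking vertex} for $H$ is an infinite emitter of $E$ that is regular in $E_{E^0\setminus H}$. If $H$ is saturated and has no breaking vertices, then $C^*(E)/I_H=C^*(E_{E^0\setminus H})$. If this holds for every hereditary set, then $H\mapsto I_H$ takes unions to sums and intersections to intersections. See \cite[Section~3]{BHRS}.

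\begin{theorem}[Main theorem of \cite{AGR}, unital case]\label{t:agr}
If a unital $C^*$-algebra is stably isomorphic to a unital graph $C^*$-algebra, then it is isomorphic to a graph $C^*$-algebra.
\end{theorem}

\begin{definition}\label{d:basic}
A $C^*$-algebra is \emph{basic} if it is stably isomorphic to
\begin{itemize}
\item[(a)] $\C$, or
\item[(b)] $C(\T)$, or
\item[(c)] a UCT Kirchberg algebra whose $K$-groups are finitely generated, with $K_1$ free and $\rank K_1\le\rank K_0$.
\end{itemize}
A \emph{basic composition series} is a finite composition series with basic subquotients. A graph with finitely many vertices is a \emph{block} if it is
\begin{itemize}
\item[(a)] one vertex with no edges, or
\item[(b)] one vertex with one loop, or
\item[(c)] strongly connected, with at least one edge, and not a single cycle.
\end{itemize}
\end{definition}

The $C^*$-algebra of a block is basic of the corresponding kind \cite{DT05,DT02}. Conversely, every basic algebra is stably isomorphic to $C^*(F)$ for a block $F$, and in case (c) one can choose $F$ with at least two loops at every vertex. This follows from \cite[Proposition~3.8]{EKTW} and the Kirchberg-Phillips theorem \cite[Theorem~8.4.1]{Ror}.

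Every nonzero projection in a basic algebra is full. The basic algebras of type~I are those in (a) and (b), and we identify their $K_0$-groups with $\Z$ by means of the rank of projections. An algebra with a basic composition series is separable and nuclear, and having such a series is invariant under stable isomorphism.

\begin{definition}\label{d:strat}
A \emph{stratification} of a $C^*$-algebra $A$ is a partition of $\Prim A$ into nonempty sets $Y_i$, called \emph{strata} and indexed by a finite partially ordered set $\Lambda$, such that for every $i\in\Lambda$:
\begin{itemize}
\item[(S1)] the set $\bigcup_{j\le i}Y_j$ is open, and every open set that meets $Y_i$ contains $\bigcup_{j<i}Y_j$;
\item[(S2)] the subquotient $A[i]$ of $A$ corresponding to the locally closed set $Y_i$ is basic.
\end{itemize}
We call $A$ \emph{stratified} if it has a stratification.
\end{definition}

For a lower set $S\subseteq\Lambda$, the set $\bigcup_{j\in S}Y_j$ is open. We denote the corresponding ideal by $A[S]$. Thus $A[i]=A[{\le}i]/A[{<}i]$. More generally, $A[j]=A[S]/A[S\setminus\{j\}]$ whenever $j$ is maximal in $S$. Each stratum is a point or a circle, and a stratified algebra has a basic composition series.

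\begin{lemma}\label{l:unique}
Let $A$ be stratified. If $x\in Y_i$, $y\in Y_j$ and $i\ne j$, then $x\in\overline{\{y\}}$ if and only if $j<i$. Every subspace of $\Prim A$ homeomorphic to $\T$ is a stratum. In particular, the stratification is unique.
\end{lemma}

\begin{proof}
The first claim is immediate from (S1). Let $Z\subseteq\Prim A$ be homeomorphic to $\T$. Points are closed in $Z$, so the strata meeting $Z$ are pairwise incomparable. For such a stratum, $Z\cap Y_i=Z\cap\bigcup_{j\le i}Y_j$ is open in $Z$. As $Z$ is connected, it lies in a single stratum. No proper subset of a circle is homeomorphic to a circle, so $Z$ is that stratum.
\end{proof}

\begin{definition}\label{d:conditions}
We consider two conditions on a stratified $C^*$-algebra $A$.
\begin{itemize}
\item[(Exp)] For every $i$, the map $\partial_0\colon K_0(A[i])\to K_1(A[{<}i])$ is zero.
\item[(Ind)] Whenever $Y_i$ is a circle, $K_1(A[i])\cong\Z$ has a generator $u_i$ with the following property. For every maximal element $j$ of $\{k\mid k<i\}$ with $A[j]$ of type~I, the image of $u_i$ under
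\[
K_1(A[i])\xrightarrow{\ \partial_1\ }K_0(A[{<}i])\longrightarrow K_0(A[j])=\Z
\]
is strictly positive.
\end{itemize}
\end{definition}

Being stratified, (Exp) and (Ind) are invariant under stable isomorphism, and they pass to the ideals $A[S]$.

\begin{lemma}\label{l:exp}
A stratified $C^*$-algebra $A$ satisfies \textup{(Exp)} if and only if $K_1(A[S])\to K_1(A)$ is injective for every lower set $S$.
\end{lemma}

\begin{proof}
If $K_1(A[{<}i])\to K_1(A)$ is injective, then so is $K_1(A[{<}i])\to K_1(A[{\le}i])$, and the exponential map at $i$ is zero. Conversely, assume (Exp) and let $i$ be minimal in $\Lambda\setminus S$. The exponential map $K_0(A[i])\to K_1(A[S])$ factors through the one in (Exp). Hence $K_1(A[S])\to K_1(A[S\cup\{i\}])$ is injective. Finitely many such steps lead from $S$ to $\Lambda$.
\end{proof}

Two Busby maps $\tau,\tau'\colon Q\to\mathcal Q(B)$ are \emph{strongly equivalent}, written $\tau\approx\tau'$, if they are conjugate by a unitary from $\mathcal M(B)$. For a $*$-homomorphism $\sigma\colon Q\to\mathcal M(B)$, we write $\dot\sigma$ for the induced Busby map.

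\begin{theorem}[Theorem~6 of \cite{EK}]\label{t:ek}
Let $0\to B\to C\to Q\to0$ be a unital extension of separable $C^*$-algebras with Busby map $\tau$, where $B$ is stable and $Q$ is nuclear. Suppose that for each $x\in C\setminus B$, the algebra $\overline{xBx^*}$ contains a stable subalgebra that is full in $B$. Then $\tau\oplus\dot\sigma\approx\tau$ for every unital $*$-homomorphism $\sigma\colon Q\to\mathcal M(B)$.
\end{theorem}

We use only this unital statement, which is not affected by the correction in \cite{Gabe}.

\begin{theorem}[\cite{Rob}]\label{t:robert}
A $\sigma$-unital $C^*$-algebra of finite nuclear dimension is stable if it has no nonzero unital quotient and no nonzero bounded trace.
\end{theorem}

\section{Extensions by stenotic ideals}

\begin{definition}
Following the terminology of \cite{ERR}, an ideal $B$ of $C$ is \emph{stenotic} if every ideal of $C$ contains $B$ or is contained in $B$.
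\end{definition}

If $B$ is stenotic in $C$ and $C'\subseteq C$ is a hereditary subalgebra, then $B\cap C'$ is stenotic in $C'$, because each ideal of $C'$ is the intersection of $C'$ with an ideal of $C$. The second half of (S1) says precisely that $A[{<}i]$ is stenotic in $A[{\le}i]$.

\begin{lemma}\label{l:stable}
If $B$ has a basic composition series and no nonzero unital quotient, then $B$ is stable.
\end{lemma}

\begin{proof}
By \cite[Corollary~2.8, Proposition~2.9 and Theorem~7.5]{WZ}, $B$ has finite nuclear dimension. By Theorem~\ref{t:robert}, it remains to exclude a nonzero bounded trace.

Given such a trace, consider the first ideal $B_k$ of the series on which it is nonzero. Then $B_k/B_{k-1}$ has a nonzero bounded trace, so it is not purely infinite and must be of type~I. By the Krein-Milman theorem, applied to the positive traces of norm at most one, it has an extremal tracial state. The associated representation generates a finite factor of type~I. Hence $B_k$ has a finite-dimensional irreducible representation. This extends to $B$ and gives a nonzero unital quotient, a contradiction.
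\end{proof}

\begin{lemma}\label{l:large}
Let $C$ be separable, and let $B$ be a nonzero proper stenotic ideal of $C$ with a basic composition series. Then $B$ is stable and essential, and $\overline{xBx^*}$ is stable and full in $B$ for every $x\in C\setminus B$.
\end{lemma}

\begin{proof}
Put $C'=\overline{xCx^*}$ and $B'=B\cap C'=\overline{xBx^*}$. The ideal generated by $C'$ is not contained in $B$, so it contains $B$. Thus $B'$ is a full hereditary subalgebra of $B$, and it has a basic composition series.

Suppose $B'/L$ is a nonzero unital quotient of $B'$. Then $C'/L=(B'/L)\oplus M$, where $M\cong C'/B'\ne0$. The preimage of $M$ in $C'$ neither contains $B'$ nor is contained in it, although $B'$ is stenotic in $C'$. So there is no such quotient, and $B'$ is stable by Lemma~\ref{l:stable}.

Taking $x$ strictly positive in $C$ shows that $B$ is stable. The annihilator of $B$ cannot contain $B$, so it lies in $B$ and is zero.
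\end{proof}

\begin{lemma}\label{l:lift}
Let $J$ be separable, nuclear and stable, and let $B$ be a stenotic ideal of $J$ with a basic composition series. If $q\in J/B$ is a nonzero projection with $\partial_0[q]=0$, then $q$ is equivalent to the image of a projection in $J$.
\end{lemma}

\begin{proof}
We may assume $B\ne0$. The algebra $J/B$ is stable, so it is essential in its unitization. Hence, if $L$ is an ideal of the unitization $\widetilde J$ with $L\not\subseteq B$, then $L\cap J\not\subseteq B$, and so $B\subseteq L$. Thus $B$ is stenotic in $\widetilde J$. By Lemma~\ref{l:large}, Theorem~\ref{t:ek} applies to the Busby map $\tau\colon\widetilde J/B\to\mathcal Q(B)$.

Since $B$ is stable, $\mathcal M(B)$ contains a unital copy of $\mathbb B(\ell^2)$. A faithful unital representation of infinite multiplicity therefore gives a unital $\sigma\colon\widetilde J/B\to\mathcal M(B)$ with $\sigma(q)\sim1$. From $\tau\approx\tau\oplus\dot\sigma$ we get $1\precsim\tau(q)$. As $1$ is properly infinite, $\tau(q)$ is full and properly infinite.

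We have $K_0(\mathcal M(B))=0$. Hence $[1]=0$ in $K_0(\mathcal Q(B))$, and the exponential map $K_0(\mathcal Q(B))\to K_1(B)$ is injective, so $[\tau(q)]=0$ too. Full properly infinite projections with the same class are equivalent \cite[Proposition~4.1.4]{Ror}. Thus $\tau(q)\sim1$, and $\tau(q)\oplus0$ is homotopic to $1\oplus0$ in $\mathsf M_2(\mathcal Q(B))$. These two projections are then conjugate by a unitary homotopic to the identity, and such unitaries lift. So $\tau(q)\oplus0$ lifts to a projection in $\mathsf M_2(\mathcal M(B))$.

This lift lies in $\mathsf M_2(J)$, because $J$ is the preimage of $\tau(J/B)$ in $\mathcal M(B)$. Since $J$ is stable, the lift is equivalent to a projection in $J$.
\end{proof}

\begin{lemma}\label{l:positive}
Let $B$ be a nonzero stable stratified $C^*$-algebra satisfying \textup{(Exp)}.
\begin{itemize}
\item[(1)] $B$ contains a full projection.
\item[(2)] Let $g\in K_0(B)$. Suppose the image of $g$ in $K_0(B[j])$ is strictly positive for every maximal $j\in\Lambda$ with $B[j]$ of type~I. Then $g$ is the class of a full projection in $B$.
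\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda'$ be the set of maximal elements of $\Lambda$ and put $B_0=B[\Lambda\setminus\Lambda']$, so that $B/B_0=\bigoplus_{j\in\Lambda'}B[j]$. By (S1), a projection in $B$ is full as soon as its image in $B[j]$ is nonzero for each $j\in\Lambda'$.

Choose nonzero projections $q_j\in B[j]$ for $j\in\Lambda'$. By Lemma~\ref{l:lift}, there are projections $P_j\in B[{\le}j]$ whose images in $B[j]$ are equivalent to $q_j$. Their direct sum $P\in B$ is full. This proves (1).

For (2), choose $q_j$ to represent the image of $g$. This is possible by hypothesis if $B[j]$ is of type~I, and always if $B[j]$ is a Kirchberg algebra. Then $g-[P]$ is the image of some $h\in K_0(B_0)$. If $B_0=0$ we are done, so assume $B_0\ne0$.

We claim that $PB_0P$ is stable. It is a full hereditary subalgebra of $B_0$, so it has a basic composition series. A nonzero unital quotient $PB_0P/L$ would be a direct summand of $PBP/L$. Its primitive ideal space would then be a nonempty closed subset of $\Prim(PBP)=\Prim B$ that meets no maximal stratum. This contradicts Lemma~\ref{l:unique}, and the claim follows from Lemma~\ref{l:stable}.

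Thus $PB_0P\cong B_0$, and by (1) this algebra is the stabilization of a unital $C^*$-algebra. Hence $h=[a]-[b]$ for projections $a,b\in PB_0P$. The projection $(P-b)\oplus a$ has class $g$. It is full, since its image in $B/B_0$ is equivalent to that of $P$.
\end{proof}

\begin{definition}\label{d:attachment}
Let $Q$ and $D$ be nonzero unital separable $C^*$-algebras with $Q$ nuclear, and let $D_0$ be a nonzero ideal of $D$. An \emph{attachment of $Q$ to $D$ along $D_0$} consists of a unital separable $C^*$-algebra $A$, a projection $p\in A$ with complement $p^\perp=1-p$, and identifications
\[
p^\perp Ap^\perp=D,\qquad A/I=Q,
\]
where $I$ is the ideal generated by $p^\perp$. We require that $\clspan p^\perp ApAp^\perp=D_0$ and that $pIp$ is stenotic in $pAp$.

The space $X=pAp^\perp$ is then a $pIp$--$D_0$ imprimitivity bimodule. We let
\[
\kappa(A)\in KK^1(Q,D_0)
\]
be the product of the class of $0\to pIp\to pAp\to Q\to0$ with $[X]\in KK(pIp,D_0)$.
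\end{definition}

The linking algebra of $X$ is the ideal $I\cap\clspan ApA$. It contains $pIp$ and $D_0$ as full corners, and $[X]$ is the first inclusion followed by the $KK$-inverse of the second.

\begin{proposition}\label{p:attachment}
Let $A_1$ and $A_2$ be attachments of $Q$ to $D$ along $D_0$, where $D_0$ has a basic composition series. If $\kappa(A_1)=\kappa(A_2)$, then $A_1\otimes\K\cong A_2\otimes\K$.
\end{proposition}

\begin{proof}
Write $p_k,I_k,X_k$ for the data of $A_k$, and put $\HH=\ell^2(D_0)$. The algebra $\K(X_k)=p_kI_kp_k$ is stably isomorphic to $D_0$, so Lemma~\ref{l:large} applies to it as an ideal of $p_kA_kp_k$. In particular, the left action $\lambda_k\colon p_kA_kp_k\to\mathcal L(X_k)$ is faithful and $\K(X_k)$ is stable. Stability gives $X_k\cong\ell^2(X_k)$. Since $X_k$ is full over $D_0$ and countably generated, $\ell^2(X_k)\cong\HH$ by \cite[Proposition~7.4]{Lan}. So $\lambda_k$ induces a unital Busby map
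\[
\tau_k\colon Q\to\mathcal L(X_k)/\K(X_k)\cong\mathcal Q(D_0\otimes\K).
\]
It represents $\kappa(A_k)$ and satisfies the hypothesis of Theorem~\ref{t:ek}.

We first show that $\tau_1\oplus0\approx\tau_2\oplus0$, where $0$ acts on $\HH$. Let $\sigma\colon Q\to\mathcal L(\HH)$ be any $*$-homomorphism, let $\sigma'$ be its restriction to $\sigma(1)\HH$, and let $\sigma_0\colon Q\to\mathcal L(\HH)$ be a unital $*$-homomorphism. By Kasparov's stabilization theorem, both $\HH\oplus\sigma(1)\HH$ and $(1-\sigma(1))\HH\oplus\HH$ are isomorphic to $\HH$. Two applications of Theorem~\ref{t:ek} give
\[
\tau_k\oplus\dot\sigma\oplus0\approx\tau_k\oplus(\dot\sigma_0\oplus\dot\sigma')\oplus0\approx\tau_k\oplus0 .
\]
As $Q$ is nuclear, $KK^1(Q,D_0)=\operatorname{Ext}(Q,D_0)$. The hypothesis thus means that $\tau_1\oplus\dot\sigma_1\approx\tau_2\oplus\dot\sigma_2$ for some $\sigma_1$ and $\sigma_2$. It follows that there is a unitary $U\colon X_1\oplus\HH\to X_2\oplus\HH$ conjugating $\tau_1\oplus0$ to $\tau_2\oplus0$.

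A Hilbert $D_0$-module is also a Hilbert $D$-module, with the same adjointable and compact operators. Consider the Hilbert $D$-modules $Z_k=X_k\oplus\HH\oplus D$ and the separable $C^*$-algebras
\[
C_k=\{\lambda_k(a)\oplus0\oplus0\mid a\in p_kA_kp_k\}+\K(Z_k)\subseteq\mathcal L(Z_k).
\]
The unitary $U\oplus1_D$ conjugates $C_1$ onto $C_2$. It remains to show that $A_k$ is isomorphic to a full corner of $C_k$.

Let $A_k$ act by left multiplication on $A_kp_k^\perp=X_k\oplus D$. This maps $I_k$ onto $\K(X_k\oplus D)$, and it maps $a\in p_kA_kp_k$ to $\lambda_k(a)\oplus0$. If $a\in A_k$ acts as zero, then $ap_k^\perp=a^*p_k^\perp=0$, so $a\in p_kA_kp_k$ and $\lambda_k(a)=0$. The action is therefore faithful. Since $A_k=p_kA_kp_k+I_k$, we obtain $A_k\cong R_kC_kR_k$ with $R_k=1\oplus0\oplus1\in C_k$. The projection $0\oplus0\oplus1$ generates $\K(Z_k)$ as an ideal, and $R_k$ is a unit modulo $\K(Z_k)$. Hence $R_k$ is full.
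\end{proof}

\section{Graph $C^*$-algebras over graphs with finitely many vertices}

\begin{definition}\label{d:attach-graph}
Let $E$ be a graph with finitely many vertices, let $H\subseteq E^0$ be hereditary, and put $G=E_H$ and $F=E_{E^0\setminus H}$. An \emph{exit} is an edge from $F^0$ to $H$. We say that $E$ is obtained by \emph{attaching $F$ to $G$} if
\begin{itemize}
\item $F$ is a block,
\item every regular vertex of $F$ emits finitely many exits, and
\item if $F$ has no edges, then each vertex of $G$ receives either no exit or infinitely many.
\end{itemize}
\end{definition}

In this situation $H$ is saturated and has no breaking vertices, so $C^*(E)/I_H=C^*(F)$.

\begin{lemma}\label{l:graph-stenotic}
Suppose $E$ is obtained by attaching $F$ to $G$, and put $p=p_{F^0}$. Then $pI_Hp$ is stenotic in $pC^*(E)p$. If there is at least one exit, then $C^*(E)$ is an attachment of $C^*(F)$ to $C^*(G)$ along the ideal generated by $\{p_{r(f)}\mid f\text{ an exit}\}$.
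\end{lemma}

\begin{proof}
Call a path an \emph{exit path} if its last edge is an exit. Every path from $F^0$ to $H$ begins with a unique exit path. Hence
\[
X=pC^*(E)p^\perp=\clspan\{s_\alpha d\mid\alpha\text{ an exit path},\ d\in C^*(G)\},
\]
and $s_\alpha^*s_\beta=\delta_{\alpha,\beta}p_{r(\alpha)}$ for exit paths $\alpha$ and $\beta$. So $\clspan X^*X$ is the stated ideal of $C^*(G)$, and only the first claim remains to be proved.

Let $L$ be an ideal of $C^*(E)$ with $pLp\not\subseteq I_H$. It suffices to show that $p_{r(f)}\in L$ for every exit $f$, since then $X\subseteq L$ and $pI_Hp=\clspan XX^*\subseteq L$. If $\nu$ is a path with $r(\nu)\in H$, then $s_\nu^*s_\alpha\ne0$ for at most one exit path $\alpha$. Therefore
\begin{equation}\label{e:vanish}
\lim_n\|as_{\alpha_n}\|=0
\end{equation}
for all $a\in I_H$ and all sequences $(\alpha_n)$ of distinct exit paths.

Suppose $F$ is of kind (a) or (c). Then $C^*(F)$ is simple, so $L$ contains an element $x=p+a$ with $a\in I_H$. There is a sequence of distinct exit paths $\alpha_n$ with range $r(f)$. In case (a) take edges parallel to $f$, and in case (c) take $\gamma^nf$ for a cycle $\gamma$ based at $s(f)$. By \eqref{e:vanish}, $s_{\alpha_n}^*xs_{\alpha_n}\to p_{r(f)}$, so $p_{r(f)}\in L$.

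Suppose $F$ is a single loop $l$. Then $L$ contains an element $x=t+a$, where $a\in I_H$, $t\in C^*(s_l)$, and the image $h\in C(\T)$ of $t$ is positive and nonzero. Put $\alpha_n=l^nf$. The element $s_l$ is an isometry in $pC^*(E)p$, and
\[
s_{\alpha_n}^*s_l^j(s_l^*)^ks_{\alpha_n}=\delta_{j,k}\,p_{r(f)}\qquad(n\ge j,k\ge0).
\]
By linearity, continuity and \eqref{e:vanish}, $s_{\alpha_n}^*xs_{\alpha_n}\to(\int_\T h)\,p_{r(f)}$, where the integral is taken with respect to normalized Haar measure. Again $p_{r(f)}\in L$.
\end{proof}

\begin{proposition}\label{p:necessary}
If $E$ has finitely many vertices, then $C^*(E)$ is stratified and satisfies \textup{(Exp)} and \textup{(Ind)}.
\end{proposition}

\begin{proof}
By \cite[Theorem~3.4 and Proposition~3.10]{AGR}, we may replace $E$, without changing the stable isomorphism class of $A=C^*(E)$, so that two things hold. Every regular vertex supports a loop, and every infinite emitter emits either no edge or infinitely many edges to any given vertex. All hereditary sets are then saturated and have no breaking vertices.

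Let $\Lambda$ be the set of classes of mutually reachable vertices, allowing paths of length zero. Put $j\le i$ if there is a path from $i$ to $j$. Lower sets $S$ correspond to hereditary sets $H_S$. The map $S\mapsto U_S=\Prim I_{H_S}$ preserves unions and intersections. Hence the sets $Y_i=U_{\le i}\setminus U_{<i}$ are disjoint, and $U_S=\bigcup_{i\in S}Y_i$. So $A[S]=I_{H_S}$.

Fix $i$ and let $F$ be the subgraph induced on $i$. If $F$ has no edges, its only vertex is a sink or an infinite emitter of $E$. If $F$ has edges, every infinite emitter of $E$ lying in $F$ is an infinite emitter of $F$. The regular vertices of $F$ are then regular in $E$ and support loops, so $F$ can be a single cycle only if it is a single loop. In all cases, $E_{H_{\le i}}$ is obtained by attaching the block $F$ to $E_{H_{<i}}$.

The projection $p=p_{F^0}$ is full in $A[{\le}i]$, and
\[
0\to pA[{<}i]p\to pAp\to C^*(F)\to0
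\]
is the extension of Lemma~\ref{l:graph-stenotic}. This gives (S1) and (S2). The group $K_0(C^*(F))$ is generated by the vertex projections \cite{DT02}, and these lift. This gives (Exp).

Finally, suppose $F$ is a loop $l$, and let $u_i$ be the class of the image of $s_l^*$. Then $\partial_1(u_i)=\sum_f[p_{r(f)}]$, where $f$ runs over the exits. If $j$ is maximal below $i$, a path from $i$ to $j$ visits no other class, so some exit ends in $j$. The image of $\partial_1(u_i)$ in $K_0(A[j])$ is therefore the class of a nonzero projection. This gives (Ind).
\end{proof}

\begin{definition}
Let $F$ be a block, and let $\xi_F\in KK^1(C^*(F),\mathcal K_F)$ be the class of the extension
\[
0\to\mathcal K_F\to\mathcal T(F)\to C^*(F)\to0 .
\]
The ideal $\mathcal K_F$ is a direct sum of elementary $C^*$-algebras, one for each $v\in F^0_\reg$, with matrix units $s_\mu g_vs_\nu^*$ where $r(\mu)=r(\nu)=v$. For separable $B$, evaluation at the classes $[g_v]$ thus identifies $KK(\mathcal K_F,B)$ with $K_0(B)^{F^0_\reg}$. Taking the Kasparov product with $\xi_F$ defines
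\[
\beta_F\colon K_0(B)^{F^0_\reg}\to KK^1(C^*(F),B).
\]
\end{definition}

For finite matrices, computations of the following kind go back to \cite{Cun}; see also \cite[Section~2]{Ben}.

\begin{lemma}\label{l:class}
Let $F$ be a block and let $B$ be separable.
\begin{itemize}
\item[(1)] Every element of $KK^1(C^*(F),B)$ that induces the zero map $K_0(C^*(F))\to K_1(B)$ lies in the range of $\beta_F$.
\item[(2)] For every $g\in K_0(B)$, the family $\bigl((|s_F^{-1}(v)|-1)g\bigr)_v$ lies in the kernel of $\beta_F$.
\item[(3)] If $F$ is a loop and $z\in C^*(F)$ is the canonical unitary, then $\beta_F(\eta)$ maps $[z]$ to $-\eta$.
\item[(4)] Suppose $E$ is obtained by attaching $F$ to $G$, with at least one exit, and let $B$ be the ideal of $C^*(G)$ in Lemma~\ref{l:graph-stenotic}. Then $\kappa(C^*(E))=\beta_F(\eta)$, where $\eta_v$ is the sum of $[p_{r(f)}]$ over the exits $f$ with $s(f)=v$.
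\end{itemize}
\end{lemma}

\begin{proof}
The inclusion $\C^{F^0}\to\mathcal T(F)$ is a $KK$-equivalence. This is trivial in case (a). Otherwise it is \cite[Theorem~4.4]{Pim}, since $\mathcal T(F)$ is the Toeplitz algebra of the graph correspondence \cite{FR}. So evaluation at the classes $[p_v]$ identifies $KK^n(\mathcal T(F),B)$ with $K_n(B)^{F^0}$. As $C^*(F)$ is nuclear, there is an exact sequence
\[
K_0(B)^{F^0}\longrightarrow K_0(B)^{F^0_\reg}\xrightarrow{\ \beta_F\ }KK^1(C^*(F),B)\longrightarrow K_1(B)^{F^0}.
\]
The last map is evaluation at the classes $[p_v]$, which proves (1). Since $[g_v]=[p_v]-\sum_{s(e)=v}[p_{r(e)}]$ in $K_0(\mathcal T(F))$, the first map is
\[
(x_v)_v\mapsto\Bigl(x_v-\sum_{s(e)=v}x_{r(e)}\Bigr)_v .
\]
Taking all $x_v=-g$ proves (2). In (3), the index map of the Toeplitz extension sends $[z]$ to $-[g_v]$.

For (4), put $p=p_{F^0}$. The generators of $C^*(E)$ indexed by $F$ define a $*$-homomorphism $\mathcal T(F)\to pC^*(E)p$ that induces the identity on $C^*(F)$. Let $\phi\colon\mathcal K_F\to pI_Hp$ be its restriction. By naturality, the class of $0\to pI_Hp\to pC^*(E)p\to C^*(F)\to0$ is $\phi_*(\xi_F)$. Now $\phi(g_v)=\sum_fs_fs_f^*$, summed over the exits emitted by $v$. Each such $s_f$ lies in $X=pC^*(E)p^\perp$, so $[X]$ maps $[s_fs_f^*]$ to $[p_{r(f)}]$.
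\end{proof}

\begin{lemma}\label{l:outsplit}
Let $D$ be a unital graph $C^*$-algebra and let $d_1,\dots,d_m$ be projections in $D\otimes\K$. Then there are a graph $G$ with finitely many vertices and an isomorphism $D\cong C^*(G)$ under which each $d_k$ is equivalent to a finite direct sum of vertex projections.
\end{lemma}

\begin{proof}
Write $D=C^*(E)$. By \cite{HLMRT}, in the form of \cite[Theorem~4.2]{AGR}, each $d_k$ is equivalent to a finite direct sum of projections
\[
p_{v,T}=p_v-\sum_{e\in T}s_es_e^*,
\]
where $T\subseteq s^{-1}(v)$ is finite, and is empty unless $v$ is an infinite emitter. Let $T_v$ be the union of the finitely many sets $T$ that occur at $v$. Since
\[
p_{v,T}\sim p_{v,T_v}\oplus\bigoplus_{e\in T_v\setminus T}p_{r(e)},
\]
each $d_k$ is equivalent to a finite direct sum of projections of the forms $p_w$ and $p_{v,T_v}$.

Let $G$ be obtained by out-splitting each $v$ with $T_v\ne\emptyset$ into two vertices $v^1$ and $v^2$, according to the partition $T_v$, $s^{-1}(v)\setminus T_v$. By \cite[Theorem~3.2]{BP}, there is an isomorphism $C^*(E)\to C^*(G)$ sending the generator of each vertex or edge to the sum of the generators of its copies. The vertex $v^1$ is regular and emits exactly the copies of the edges in $T_v$. So $\sum_{e\in T_v}s_es_e^*$ is sent to $p_{v^1}$, and $p_{v,T_v}$ is sent to $p_{v^2}$.
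\end{proof}

\begin{proposition}\label{p:realize}
Let $F$ be a block, let $D$ be a unital graph $C^*$-algebra, and let $D_0$ be a nonzero ideal of $D$. Let $d_v$, $v\in F^0$, be full projections in $D_0\otimes\K$. Then there is a graph $E$ with finitely many vertices such that $C^*(E)$ is an attachment of $C^*(F)$ to $D$ along $D_0$ and
\[
\kappa(C^*(E))=\beta_F\bigl(([d_v])_{v\in F^0_\reg}\bigr).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{l:outsplit}, we may write $D=C^*(G)$ in such a way that $d_v$ is equivalent to the direct sum, over $w\in G^0$, of $N(v,w)<\infty$ copies of $p_w$. The partial isometries implementing these equivalences lie in the ideal $D_0\otimes\K$. Hence the projections $p_w$ with $N(v,w)>0$ lie in $D_0$ and generate it as an ideal, and $[d_v]=\sum_wN(v,w)[p_w]$ in $K_0(D_0)$.

Let $E$ be the disjoint union of $F$ and $G$ with the following edges added. If $F$ has edges, add $N(v,w)$ edges from $v$ to $w$. If $F$ has no edges, add infinitely many edges from $v$ to $w$ whenever $N(v,w)>0$; in this case $F^0_\reg$ is empty. Then $E$ is obtained by attaching $F$ to $G$, and Lemmas~\ref{l:graph-stenotic} and~\ref{l:class}(4) give the result.
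\end{proof}

\section{Unital $C^*$-algebras that are isomorphic to graph $C^*$-algebras}

\begin{theorem}\label{t:main}
For a $C^*$-algebra $A$, the following are equivalent.
\begin{itemize}
\item[(1)] $A$ is stably isomorphic to a unital graph $C^*$-algebra.
\item[(2)] $A$ is stratified and satisfies \textup{(Exp)} and \textup{(Ind)}.
\end{itemize}
If $A$ is unital, they are also equivalent to:
\begin{itemize}
\item[(3)] $A$ is isomorphic to a graph $C^*$-algebra.
\end{itemize}
\end{theorem}

\begin{proof}
Proposition~\ref{p:necessary} shows that (1) implies (2). For unital $A$, (1) and (3) are equivalent by Theorem~\ref{t:agr}.

We prove that (2) implies (1) by induction on $|\Lambda|$, the case $\Lambda=\emptyset$ being trivial. We may assume that $A$ is stable. Choose a maximal $i\in\Lambda$ and put
\[
I=A[\Lambda\setminus\{i\}],\qquad J=A[{\le}i],\qquad B=I\cap J=A[{<}i].
\]
Then $A=I+J$ and $A/I=J/B=A[i]$. By induction, $I$ is the stabilization of a unital graph $C^*$-algebra. Choose a block $F$ with $A[i]\cong C^*(F)\otimes\K$, having at least two loops at each vertex if it is of kind (c). If $B=0$, then $A=I\oplus A[i]$ and we take the disjoint union of the two graphs. So assume $B\ne0$.

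We first find a full corner of $A$ that is an attachment. By (S1), (Exp) and Lemma~\ref{l:lift}, there is a projection $p\in J$ whose image $\bar p\in A[i]$ is equivalent to $1\otimes e_{11}$. Thus $\bar pA[i]\bar p\cong C^*(F)$. Since $\bar p$ is full and $B$ is stenotic, $p$ is full in $J$. Choose also a full projection $p'\in I$ such that $D=p'Ip'=p'Ap'$ is a unital graph $C^*$-algebra. As $A$ is stable, we may replace $p$ and $p'$ by equivalent projections that are orthogonal. Then
\[
A_1=(p+p')A(p+p')
\]
is a full corner of $A$. The ideal of $A_1$ generated by $p'$ is $A_1\cap I$, and the quotient by it is $\bar pA[i]\bar p$. The ideal $pIp=pBp$ is stenotic in $pAp=pJp$. Moreover,
\[
D_0:=\clspan p'A_1pA_1p'=p'Jp'=p'Bp'
\]
is a full hereditary subalgebra of $B$, so it is nonzero and has a basic composition series.

Fix an identification $\bar pA[i]\bar p=C^*(F)$. If $F$ is a loop, we arrange that $-[z]$ is the generator $u_i$ in (Ind), by composing with a reflection of $\T$ if necessary. Now $A_1$ is an attachment of $C^*(F)$ to $D$ along $D_0$. Identify $K_*(D_0)$ with $K_*(B)$, and $K_*(C^*(F))$ with $K_*(A[i])$, by the inclusions. The linking algebra of $pAp'$ is contained in $B$. By naturality, $\kappa(A_1)$ therefore induces the index map and, up to sign, the exponential map of $0\to B\to J\to A[i]\to0$. By (Exp) and Lemma~\ref{l:class}(1),
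\[
\kappa(A_1)=\beta_F(\eta)\quad\text{for some }\eta\in K_0(D_0)^{F^0_\reg}.
\]

We next show that $\eta$ can be chosen so that each $\eta_v$ is the class of a full projection $d_v\in D_0\otimes\K$. By Lemma~\ref{l:positive}(1), $D_0\otimes\K$ contains a full projection $d$.

If $F$ is of kind (a), it has no regular vertex and there is nothing to prove. If $F$ is of kind (b), then $\eta=\partial_1(u_i)$ by Lemma~\ref{l:class}(3). By (Ind) and Lemma~\ref{l:positive}(2), applied to $B$, this is the class of a full projection.

Suppose $F$ is of kind (c). As $d$ is full, we can write $\eta_v=[a_v]-m_v[d]$ with projections $a_v\in D_0\otimes\K$ and integers $m_v\ge0$. Choose an integer $m$ larger than all the $m_v$. By Lemma~\ref{l:class}(2), we may replace each $\eta_v$ by
\[
[a_v]+\bigl(m(|s_F^{-1}(v)|-1)-m_v\bigr)[d].
\]
The coefficient of $[d]$ is positive because $|s_F^{-1}(v)|\ge2$. So this is the class of a full projection.

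Finally, put $d_v=d$ for the vertices of $F$ that are not regular. Proposition~\ref{p:realize} gives a graph $E$ with finitely many vertices such that $C^*(E)$ is an attachment of $C^*(F)$ to $D$ along $D_0$ with $\kappa(C^*(E))=\kappa(A_1)$. By Proposition~\ref{p:attachment},
\[
A\otimes\K\cong A_1\otimes\K\cong C^*(E)\otimes\K. \qedhere
\]
\end{proof}

\begin{corollary}\label{c:ck}
A unital $C^*$-algebra $A$ is isomorphic to a Cuntz-Krieger algebra if and only if it is stratified, satisfies \textup{(Exp)} and \textup{(Ind)}, and has $\rank K_0(A[i])=\rank K_1(A[i])$ for all $i$.
\end{corollary}

\begin{proof}
Put $\chi=\rank K_0-\rank K_1$. By \cite[Section~3]{AR}, a unital graph $C^*$-algebra is isomorphic to a Cuntz-Krieger algebra exactly when $\chi$ vanishes on it. If $A$ is stratified, the six-term sequences give $\chi(A)=\sum_i\chi(A[i])$, and each term is nonnegative. Now apply Theorem~\ref{t:main}.
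\end{proof}

\begin{corollary}\label{c:rr0}
For a unital $C^*$-algebra $A$ with finitely many ideals, the following are equivalent.
\begin{itemize}
\item[(1)] $A$ is isomorphic to a graph $C^*$-algebra.
\item[(2)] $A$ has real rank zero and its simple subquotients are basic.
\item[(3)] The simple subquotients of $A$ are basic, and $K_1(I)\to K_1(A)$ is injective for every ideal $I$.
\end{itemize}
\end{corollary}

\begin{proof}
The space $\Prim A$ is finite and $T_0$. Its points, ordered by $y\le x$ when $x\in\overline{\{y\}}$, satisfy (S1). Hence $A$ is stratified exactly when its simple subquotients are basic, and (Ind) is then vacuous. So (1) and (3) are equivalent by Theorem~\ref{t:main} and Lemma~\ref{l:exp}.

If a graph $C^*$-algebra has finitely many ideals, then its graph satisfies Condition~(K), and the algebra has real rank zero \cite[Theorem~2.5]{HS03}. Thus (1) implies (2). If $A$ has real rank zero, then projections in matrices over $A/I$ lift \cite{BrP}, so $\partial_0\colon K_0(A/I)\to K_1(I)$ is zero. Thus (2) implies (3).
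\end{proof}

The second part of the next corollary contains the conjecture of \cite[Section~1]{EGKRT}.

\begin{corollary}\label{c:ext}
Let $0\to I\to A\to Q\to0$ be an extension with $A$ unital, where $I$ and $Q$ are stably isomorphic to unital graph $C^*$-algebras.
\begin{itemize}
\item[(1)] $A$ is isomorphic to a graph $C^*$-algebra if and only if $A$ is stratified, $A$ satisfies \textup{(Ind)}, and $\partial_0\colon K_0(Q)\to K_1(I)$ is zero.
\item[(2)] If $I$ and $Q$ have finitely many ideals, then $A$ is isomorphic to a graph $C^*$-algebra if and only if $\partial_0\colon K_0(Q)\to K_1(I)$ is zero.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem~\ref{t:main}, $I$ and $Q$ are stratified and satisfy (Exp). For (1), it suffices to show that if $A$ is stratified, then (Exp) for $A$ is equivalent to injectivity of $K_1(I)\to K_1(A)$.

By Lemma~\ref{l:unique}, the circle strata of $I$ and of $Q$ are strata of $A$. The rest of $\Prim A$ is finite, so it consists of one-point strata. Hence $I=A[W]$ for a lower set $W$, and the stratifications of $I$ and $Q$ are the restrictions of that of $A$. If $A$ satisfies (Exp), then $K_1(I)\to K_1(A)$ is injective by Lemma~\ref{l:exp}.

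Conversely, assume this map is injective. Let $S$ be a lower set, and let $x\in K_1(A[S])$ have image zero in $K_1(A)$. By Lemma~\ref{l:exp} for $Q$, the image of $x$ in $K_1(Q[S\setminus W])$ is zero. So $x$ comes from some $y\in K_1(A[S\cap W])$. Both maps
\[
K_1(A[S\cap W])\to K_1(I)\to K_1(A)
\]
are injective, the first by Lemma~\ref{l:exp} for $I$. Hence $y=0$ and $x=0$. By Lemma~\ref{l:exp}, $A$ satisfies (Exp).

In (2), $\Prim A$ is finite and each simple subquotient of $A$ is a simple subquotient of $I$ or of $Q$. As in the proof of Corollary~\ref{c:rr0}, $A$ is stratified and (Ind) is vacuous. So (2) follows from (1).
\end{proof}

\begin{example}
None of the three conditions in Corollary~\ref{c:ext}(1) can be dropped.

(1) Let $A=\{f\in C(\T,\mathsf M_2)\mid f(1)\text{ is diagonal}\}$. The kernel of $f\mapsto f(1)_{22}$ has $C(\T)$ as a full corner. The quotient is $\C$ and the extension splits, so both boundary maps vanish. But $\Prim A$ is a circle with a doubled point, so it contains two distinct circles that intersect. By Lemma~\ref{l:unique}, $A$ is not stratified.

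(2) Let $B$ be a stable basic Kirchberg algebra with $K_1(B)\ne0$. As $\mathcal Q(B)$ is properly infinite, it contains a projection $q$ with nonzero class in $K_0(\mathcal Q(B))\cong K_1(B)$. The preimage of $\C q+\C(1-q)$ in $\mathcal M(B)$ is stratified and has no circle strata, but $\partial_0\ne0$.

(3) For a nonzero integer $m$, let $T_m$ be the Toeplitz operator with symbol $z^m$. Let $A_{m,n}$ be generated by $T_m\oplus T_n$ and $\K\oplus\K$. This is an extension of $C(\T)$ by $\K\oplus\K$, and both coordinates of its Busby map are injective. So $A_{m,n}$ is stratified, with one circle above two points, and $\partial_0=0$. The index of a generator is $\pm(m,n)$. Hence $A_{m,n}$ is a graph $C^*$-algebra if and only if $mn>0$. The algebra $A_{1,-1}$ is that of the mirror quantum two-sphere; see \cite{RS}.
\end{example}

\end{document}
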